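\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmun}{Theorem}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{ex}{Example}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{que}{Question}

\def\DD{\mathbb D}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}
\def\mm{\mathbf m}
\def\ee{\mathbf e}
\def\veps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Low moments of Dirichlet polynomials]{Low moments of Dirichlet polynomials and the $H^p$ spaces of Dirichlet series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30B50. Secondary 30H10, 11L40, 41A17.}

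\begin{abstract}
We prove that the $L^p$ mean of a Dirichlet polynomial of length $N$, taken over any interval of length at least $N^{C(\log\log N)^2}$, is asymptotic to its norm in the Hardy space $\mathcal H^p$. This holds for arbitrary coefficients and every $p>0$, the essential case being that of the low moments $0<p<2$. We obtain the same conclusion for averages over Dirichlet characters and for the distribution of values. The proof rests on a dimension-free one-sided approximation theorem on the torus, which we derive from a randomized Poisson semigroup at complex times.
\end{abstract}

\maketitle

\section{Introduction}
The mean value theorem of Montgomery and Vaughan \cite{MV74} evaluates the mean square of a Dirichlet polynomial of length $N$,
\[f(s)=\sum_{n=1}^N a_nn^{-s},\]
on every interval $I\subset\RR$ whose length $|I|$ is much larger than $N$:
\begin{equation}\label{eq:MV}
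\frac1{|I|}\int_I|f(it)|^2\,dt=\left(1+\mathcal O\left(\frac N{|I|}\right)\right)\sum_{n=1}^N|a_n|^2.
\end{equation}
For other exponents, the natural main term is the norm in the Hardy space $\mathcal H^p$ of Dirichlet series, introduced by Bayart \cite{Ba02}.

\begin{defn}
Let $p_1,\ldots,p_d$ be the primes not exceeding $N$. The \emph{Bohr lift} of $f$ is the polynomial $F$ on $\CC^d$ obtained by writing $z_j$ in place of $p_j^{-s}$. For $0<p<\infty$ we set
\begin{equation}\label{eq:norm}
\|f\|_{\mathcal H^p}^p:=\int_{\TT^d}|F|^p\,d\mm=\lim_{|I|\to\infty}\frac1{|I|}\int_I|f(it)|^p\,dt.
\end{equation}
\end{defn}

The second equality is a consequence of Kronecker's theorem, and much of the theory depends on this passage from a vertical line to the torus. For instance, Queff\'elec and Seip \cite{QS15} and Bayart and Brevig \cite{BB17} decide whether a composition operator is compact by studying the distribution on $\TT^d$ of the Bohr lift of its symbol. In number theory, the same passage replaces $n^{-it}$ by a Steinhaus random multiplicative function. We ask how long $I$ must be for the passage to be legitimate, uniformly in the coefficients.

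Kronecker's theorem gives a poor answer, since the curve $(p_j^{-it})_j$ needs a time exponential in $d\sim N/\log N$ to come close to every point of $\TT^d$. If $p=2k$ is an even integer, we may apply \eqref{eq:MV} to $f^k$, and it is enough that $|I|$ be much larger than $N^k$. The other exponents cannot be reached by interpolation, which fails for the spaces $\mathcal H^p$ \cite{BM19}. H\"older's inequality loses an unbounded factor. Indeed, the product of $1+p_j^{-s}$ over the first $k$ primes has norm $(4/\pi)^k$ in $\mathcal H^1$ and norm $2^{k/2}$ in $\mathcal H^2$.

The local counterpart of our question is the embedding problem \cite{SS09}, which asks whether $\int_0^1|f(1/2+it)|^p\,dt\ll\|f\|_{\mathcal H^p}^p$. It governs the boundedness of composition operators on $\mathcal H^p$ \cite{BB19}. Chen, Fang, Guo, Hou, Shao and Zhou \cite{CFGHSZ} have recently proved the embedding for $p>2$. For $0<p<2$ it is false, because of Harper's theorem \cite{Ha20}
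\begin{equation}\label{eq:harper}
\Big\|\sum_{n\leq N}n^{-s}\Big\|_{\mathcal H^p}\asymp_p\frac{\sqrt N}{(\log\log N)^{1/4}}.
\end{equation}
Harper has also obtained upper bounds \cite{Ha23} and lower bounds \cite{Ha26} corresponding to \eqref{eq:harper} for zeta sums and character sums. These arguments make essential use of the multiplicativity of the coefficients. We know of no published analogue of \eqref{eq:MV} for arbitrary coefficients when $p$ is not an even integer.

Our first result provides one. It covers the range $0<p<2$, where the local embedding fails.

\begin{thm}\label{thm:mean}
For every $0<p<\infty$ there are constants $C,c>0$ with the following property. Let $f$ be a Dirichlet polynomial of length $N\geq16$ and let $A\geq C(\log\log N)^2$. Then, for every interval $I$ with $|I|\geq N^A$,
\[\left|\frac1{|I|}\int_I|f(it)|^p\,dt-\|f\|_{\mathcal H^p}^p\right|\leq CA^{-c}\|f\|_{\mathcal H^p}^p.\]
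The same estimate holds for the average of $\big|\sum_{n\leq N}a_n\chi(n)\big|^p$ over all Dirichlet characters $\chi$ to a modulus $Q\geq N^A$, provided that $a_n=0$ whenever $(n,Q)>1$.
\end{thm}

Thus $\log|I|$ need only exceed $\log N$ by a factor of order $(\log\log N)^2$. The condition $|I|\gg N$ is necessary, so the theorem is optimal up to this factor. We have not been able to remove it. Since $|f|^p=|f^k|^{p/k}$, the theorem for small $p$ implies the theorem for large $p$, and all our work will be done for $0<p\leq1$.

Theorem~\ref{thm:mean} converts inequalities in $\mathcal H^p$ into inequalities on finite intervals, with asymptotically the same constants. For example, let $\tau(n)$ denote the number of divisors of $n$. Helson's inequality \cite{He06} now gives
\[\frac1{|I|}\int_I\Big|\sum_{n\leq N}a_nn^{-it}\Big|\,dt\geq(1-o(1))\Big(\sum_{n\leq N}\frac{|a_n|^2}{\tau(n)}\Big)^{1/2},\qquad |I|\geq N^{C(\log\log N)^2}.\]

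We deduce Theorem~\ref{thm:mean} from a statement about the torus alone, for which we need a weighted notion of degree.

\begin{defn}
Fix real numbers $\ell_1,\ldots,\ell_d\geq1$, and put $|\alpha|=\sum_j\ell_j|\alpha_j|$ for $\alpha\in\ZZ^d$. A trigonometric polynomial $\sum c_\alpha z^\alpha$ on $\TT^d$ has \emph{degree at most} $D$ if $c_\alpha=0$ whenever $|\alpha|>D$. It is \emph{analytic} if it contains no negative powers of the variables.
\end{defn}

Our main theorem says that $|F|^p$ can be enclosed between two trigonometric polynomials which have nearly the same integral and whose degree is almost linear in the degree of $F$.

\begin{thm}\label{thm:main}
For every $0<p<\infty$ there are constants $C,c>0$, depending only on $p$, with the following property. Let $F$ be an analytic polynomial on $\TT^d$ of degree at most $D$, where $D\geq1$, and let $A\geq C$. Then there are real trigonometric polynomials $V_-$ and $V_+$ of degree at most $AD$ such that
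\[V_-\leq|F|^p\leq V_+\]
everywhere on $\TT^d$, and
\begin{equation}\label{eq:main}
\int_{\TT^d}(V_+-V_-)\,d\mm\leq CA^{-c}\|F\|_p^p+\exp\big(-e^{c\sqrt A}\big)\|F\|_{CD}^p.
\end{equation}
If $A\geq C\log^2(2D)$, the last term may be omitted.
\end{thm}

Taking $\ell_j=1$, we find that every positive cubature formula which is exact up to degree $CD\log^2(2D)$ reproduces the $L^p$ norms of analytic polynomials of degree $D$ up to a constant factor, in any number of variables.

One-sided approximation is the standard way of comparing two measures which share their low order moments. In high dimension it was used by Bazzi \cite{Baz09} and Razborov \cite{Ra09}, and we follow them in building the approximants from least squares problems. For polynomials of degree $D$ in Gaussian variables, it was recently shown in \cite{DK} that independence of order $D^2$, up to logarithms, approximately determines the distribution function. The use of a semigroup at complex times to prove dimension-free polynomial inequalities is taken from work such as that of Eskenazis and Ivanisvili \cite{EI20}.

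The semigroup adapted to the degree $|\alpha|$ is the Poisson semigroup. It moves mass by jumps, and a rare jump may land where $|F|$ is very large. This is the main obstacle when $p<2$. Our new device is to draw the jumps in advance and to switch them on analytically in the time variable. For a fixed draw, the resulting weight is again the norm of an analytic polynomial, now with values in a Hilbert space, and it can be estimated in $L^p$ for every $p>0$.

We close the introduction with two consequences. The first concerns the whole distribution of values.

\begin{cor}\label{cor:law}
Let $0<p<\infty$. There is $C>0$ such that, for every bounded continuous function $\Psi$ on $\CC$,
\[\frac1{|I|}\int_I\Psi\big(f(it)\big)\,dt-\int_{\TT^d}\Psi(F)\,d\mm\longrightarrow0\qquad(N\to\infty),\]
uniformly for $f$ of length $N$ with $\|f\|_{\mathcal H^p}\leq1$ and for intervals $I$ with $|I|\geq N^{C(\log\log N)^2}$.
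\end{cor}

The second improves the range for the coefficients usually met in number theory.

\begin{cor}\label{cor:divisor}
Let $0<p<\infty$ and $b\geq1$. There are $C,c>0$, depending only on $p$ and $b$, such that
\[\left|\frac1{|I|}\int_I|f(it)|^p\,dt-\|f\|_{\mathcal H^p}^p\right|\leq CA^{-c}\|f\|_{\mathcal H^p}^p+\frac{N^{p/2}}{(\log N)^b}\]
whenever $N\geq C$, $|a_n|\leq\tau(n)^b$, $A\geq C(\log\log\log N)^2$ and $|I|\geq N^A$.
\end{cor}

By \eqref{eq:harper}, this is an asymptotic formula for the low moments of $\sum_{n\leq N}n^{-it}$. The bounds in \cite{Ha23,Ha26} allow longer sums, but they concern the order of magnitude.

\subsection*{Organization} There are six further sections.
\begin{itemize}
\item In Section~\ref{sec:mean} we deduce Theorem~\ref{thm:mean} from Theorem~\ref{thm:main}.
\item Section~\ref{sec:prelim} collects some inequalities for analytic polynomials and constructs a measure on a sector.
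\item In Section~\ref{sec:main} we prove Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:key}.
\item Section~\ref{sec:key} constructs the randomized semigroup and proves Lemma~\ref{lem:key}.
\item The two corollaries are proved in Section~\ref{sec:cor}.
\item Section~\ref{sec:remarks} discusses the limits of our results.
\end{itemize}

\subsection*{Notation} We write $X\ll Y$ if $X\leq CY$ for a constant $C$ which, unless we say otherwise, depends only on $p$. The normalized Haar measure of a torus of any dimension is $\mm$, the corresponding (quasi-)norms are $\|\cdot\|_q$, and $\widehat h(\alpha)$ is a Fourier coefficient. Points of $\TT^d$ are multiplied coordinatewise. \emph{Vector-valued} means with values in a finite-dimensional complex Hilbert space, whose norm is written $|\cdot|$. Area measure in the plane is denoted by $\mathbf a$, and $\CC_0$ is the open right half-plane.

\section{Proof of Theorem~\ref{thm:mean}}\label{sec:mean}
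We take $\ell_j=\log p_j/\log2$, so that the Bohr lift $F$ has degree at most $D=\log N/\log2$. A multi-index $\alpha$ corresponds to the reduced fraction $m/n=\prod_jp_j^{\alpha_j}$, and $|\alpha|=\log(mn)/\log2$. Apply Theorem~\ref{thm:main} with $A/4$ in place of $A$, and put
\[Z=N^{A/4},\qquad \Gamma=\int_{\TT^d}(V_+-V_-)\,d\mm.\]
Each of the polynomials $V_\pm$ involves only fractions with $mn\leq Z$. It therefore has at most $Z^2$ terms, and its coefficients are bounded by $\|V_\pm\|_1\leq\|F\|_p^p+\Gamma$. If $m\neq n$, then $|\log(m/n)|\geq1/Z$. Hence
\[\left|\frac1{|I|}\int_IV_\pm\big(p_1^{-it},\ldots,p_d^{-it}\big)\,dt-\int_{\TT^d}V_\pm\,d\mm\right|\leq\frac{2Z^3}{|I|}\|V_\pm\|_1\leq\frac2Z\big(\|F\|_p^p+\Gamma\big).\]
Since $V_-\leq|F|^p\leq V_+$ and $Z\geq2^A$, the mean of $|f(it)|^p$ on $I$ differs from $\|F\|_p^p$ by at most $2\Gamma+2^{1-A}\|F\|_p^p$. After adjusting $C$ and $c$, we obtain for every $A\geq C$
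\begin{equation}\label{eq:general}
\left|\frac1{|I|}\int_I|f(it)|^p\,dt-\|f\|_{\mathcal H^p}^p\right|\ll A^{-c}\|f\|_{\mathcal H^p}^p+\exp\big(-e^{c\sqrt A}\big)\|f\|_{\mathcal H^{C\log N}}^p,
\end{equation}
where the last term is absent if $A\geq C(\log\log N)^2$.

For characters we use only the primes which do not divide $Q$. If $m\neq n$ and $mn\leq Z$, then $m\not\equiv n\pmod Q$. The average of $V_\pm\big((\chi(p_j))_j\big)$ over $\chi$ is therefore exactly $\int V_\pm\,d\mm$, and we conclude as before. \qed

\section{Preliminaries}\label{sec:prelim}
We start with the growth of an analytic polynomial under dilation.

\begin{lem}\label{lem:dilation}
Let $F$ be a vector-valued analytic polynomial of degree at most $D$, let $0<q<\infty$, and set
\[\Phi(t)=\int_{\TT^d}\big|F\big(e^{t\ell_1}z_1,\ldots,e^{t\ell_d}z_d\big)\big|^q\,d\mm(z).\]
Then $e^{-qDt}\Phi(t)$ is non-increasing on $\RR$.
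\begin{proof}
For each $z$, the function $w\mapsto|e^{-Dw}F(e^{w\ell_1}z_1,\ldots,e^{w\ell_d}z_d)|^q$ is subharmonic in $\CC$. Its integral over $z$ depends only on $t=\re w$, and is therefore a convex function of $t$. This function is bounded as $t\to+\infty$, so it is non-increasing.
\end{proof}
\end{lem}

Next we recall two inequalities of Weissler \cite{We80}. He proves them for $d=1$, and they extend to every $d$ by Minkowski's inequality. For $0\leq r\leq1$, let $P_r$ be the operator which multiplies $\widehat h(\alpha)$ by $r^{|\alpha_1|+\cdots+|\alpha_d|}$.

\begin{thmun}[Weissler]
If $2\leq q\leq1+r^{-2}$, then $\|P_rh\|_q\leq\|h\|_2$ for every $h\in L^2(\TT^d)$. If $0<p\leq q<\infty$ and $r^2\leq p/q$, then $\|P_rF\|_q\leq\|F\|_p$ for every analytic polynomial $F$.
\end{thmun}

Combine the second inequality with Lemma~\ref{lem:dilation} for the weights $\ell_j=1$. If $F$ has total degree at most $k$ in the usual sense, we get
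\begin{equation}\label{eq:khinchin}
\|F\|_q\leq(q/p)^{k/2}\|F\|_p,\qquad0<p\leq q<\infty.
\end{equation}

In the next two lemmas we assume that $0<p\leq1$. For vectors $a$ and $b$ we set
\[\delta(a,b)=|a-b|^2\big(|a|+|b|\big)^{p-2},\qquad\delta(0,0)=0.\]
Let $\nu$ be the measure on $\TT^d$ obtained by placing $\ell_j|1-x|^{-2}\,d\mm(x)$ on the $j$th coordinate circle $\{(1,\ldots,1,x,1,\ldots,1):x\in\TT\}$, for $j=1,\ldots,d$. The following inequality of Bernstein type is the main place where analyticity is used.

\begin{lem}\label{lem:energy}
If $F$ is a vector-valued analytic polynomial of degree at most $D$, then
\[\iint\delta\big(F(z),F(zx)\big)\,d\mm(z)\,d\nu(x)\ll D\|F\|_p^p.\]
\begin{proof}
By replacing $F$ with $(F,\veps)$ and letting $\veps\to0$, we may assume that $F$ has no zeros. We first note that
\begin{equation}\label{eq:mazur}
\delta(a,b)\ll\big||a|^{p/2-1}a-|b|^{p/2-1}b\big|^2.
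\end{equation}
Indeed, suppose that $|a|=1\geq|b|$. If $|b|\leq1/2$, both sides are comparable to $1$. Otherwise both are comparable to $(1-|b|)^2+\big|a-b/|b|\big|^2$.

Consider first a zero-free polynomial $F$ of one variable, and put $u=|F|^{p/2-1}F$. Then $|\nabla u|^2\leq2|F|^{p-2}|F'|^2$, while
\[\Delta|F|^p=2p|F|^{p-2}|F'|^2+p(p-2)|F|^{p-4}|\langle F',F\rangle|^2\geq p^2|F|^{p-2}|F'|^2.\]
By Parseval's identity, the Dirichlet principle and Green's formula,
\begin{align*}
\iint_{\TT^2}\frac{|u(zx)-u(z)|^2}{|1-x|^2}\,d\mm(z)\,d\mm(x)&=\sum_{n\in\ZZ}|n||\widehat u(n)|^2\leq\frac1{2\pi}\int_\DD|\nabla u|^2\,d\mathbf a\\
&\ll\frac1{2\pi}\int_\DD\Delta|F|^p\,d\mathbf a=\frac d{dt}\Big|_{t=0}\int_\TT|F(e^tz)|^p\,d\mm(z).
\end{align*}
In $d$ variables we apply this to $z_j$, integrate in the other variables, multiply by $\ell_j$ and sum over $j$. By \eqref{eq:mazur}, the integral in the statement is $\ll\Phi'(0)$, where $\Phi$ is the function of Lemma~\ref{lem:dilation} with $q=p$. That lemma gives $\Phi'(0)\leq pD\Phi(0)$.
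\end{proof}
\end{lem}

\begin{lem}\label{lem:twopoint}
If $a,b,v$ are vectors and $|v|\leq\eta|a-b|$, where $\eta\geq0$, then
\[|a+v|^p+|b-v|^p-|a|^p-|b|^p\ll(\eta^p+\eta^3)\,\delta(a,b).\]
\begin{proof}
We may assume that $|a|+|b|=1$, so that $\delta(a,b)=|a-b|^2\leq1$. If $(1+\eta)|a-b|>1/4$, then the left-hand side is at most
\[2|v|^p\leq2\eta^p\leq32\eta^p(1+\eta)^2|a-b|^2.\]
Otherwise $|a|\geq3/8$, and for $0\leq t\leq1$ the points $a+tv$ and $b-tv$ lie in the closed ball of radius $1/4$ about $a$. On this ball the gradient $g$ of $|\cdot|^p$ is Lipschitz with a constant $\ll1$. The left-hand side equals
\[\int_0^1\re\big\langle g(a+tv)-g(b-tv),v\big\rangle\,dt\ll(1+2\eta)\eta|a-b|^2.\qedhere\]
\end{proof}
\end{lem}

The last lemma of this section is responsible for the double exponential in \eqref{eq:main}. It gives a measure of mass one, concentrated near the origin, which almost annihilates exponentially decaying analytic functions.

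\begin{lem}\label{lem:sector}
Let $0<\gamma\leq1/10$, $\rho=e^{1/\gamma}$ and $\Sigma=\{w:0<|w|\leq\rho,\ |\arg w|\leq\pi/2-\gamma\}$. There is a complex measure $\lambda$ on $\Sigma$, with $\lambda(\Sigma)=1$, which has the following properties.
\begin{itemize}
\item[(a)] The integral $\int(1+|w|^{1/2})e^{\gamma|w|/2}\,d|\lambda|(w)$ is bounded by an absolute constant.
\item[(b)] If $v$ is analytic in $\CC_0$ and $|v(w)|\leq e^{-a\re w}$ on $\Sigma$, where $a\geq30$, then
\[\left|\int v\,d\lambda\right|\leq2e^{-a\gamma\rho/4}.\]
\end{itemize}
\begin{proof}
Put $\vartheta=\pi/2-\gamma$ and define $\kappa$ by $\kappa\vartheta=\pi/2+\gamma$. Then $1<\kappa\leq1+2\gamma$. Consider
\[G(w)=\int_1^2\big(e^{tw^\kappa}-e^{-tw}\big)\,dt,\qquad w\in\CC_0.\]
On the rays $\arg w=\pm\vartheta$ we have $\re w^\kappa=-|w|^\kappa\sin\gamma$ and $\re w=|w|\sin\gamma$. Since $\sin\gamma\geq\gamma/2$, it follows that on these rays
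\begin{equation}\label{eq:G}
|G(w)|\leq3|w|\quad\text{if }|w|\leq1,\qquad|G(w)|\leq4|w|^{-1}e^{-\gamma|w|/2}\quad\text{if }|w|\geq1.
\end{equation}
Orient the union of the two rays upwards. We have $\int_0^\infty\im(e^{-r\omega})\,dr/r=-\arg\omega$ for $\omega\in\CC_0$, and $e^{i\kappa\vartheta}=-e^{-i\vartheta}$. Therefore
\[\frac1{2\pi i}\int G(w)\,\frac{dw}w=\frac1\pi\int_0^\infty\im G(re^{i\vartheta})\,\frac{dr}r=\frac1\pi\Big(\frac\vartheta\kappa+\vartheta\Big)=\frac1\kappa.\]
By \eqref{eq:G}, the part of this integral where $|w|\leq\rho$ is a real number $m_0\geq1/2$. We set $d\lambda=G(w)\,dw/(2\pi im_0w)$ on this part of the rays. Then $\lambda(\Sigma)=1$, and (a) follows from \eqref{eq:G}.

For (b), note that $v(w)G(w)/w$ is bounded on $\Sigma$. By Cauchy's theorem we may move the contour to the arc $w=\rho e^{i\phi}$, $|\phi|\leq\vartheta$. Since $\rho^{\kappa-1}\leq e^2$ and $\cos\kappa\phi\leq\cos\phi$, we have $\re w^\kappa\leq e^2\re w$ on this arc. Hence $|G(w)|\leq2e^{15\re w}$ there, and
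\[|v(w)G(w)|\leq2e^{-a\re w/2}\leq2e^{-a\gamma\rho/4}.\]
The arc has angle less than $\pi$, and (b) follows.
\end{proof}
\end{lem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
The proof depends on the following lemma, whose proof is deferred to Section~\ref{sec:key}. A \emph{random function} is a measurable function on the product of $\TT^d$ and a probability space. Expectation is denoted by $\EE$, and Fourier coefficients are taken in the variable of $\TT^d$.

\begin{lem}\label{lem:key}
Let $0<p\leq1$. There are constants $B\geq1$ and $c_0>0$, depending only on $p$, with the following property. Let $F$ be an analytic polynomial of degree at most $D$, where $D\geq1$, and let $0<\gamma\leq1/10$ and $L\geq1$. Then there are a probability space, a random function $X\geq0$ with
\[\EE\int X^p\,d\mm\ll\|F\|_p^p,\]
and linear maps $T_\zeta$, $\zeta\in\CC_0$, from bounded random functions to $L^2(\TT^d)$. These satisfy $T_\zeta1=1$, the function $\zeta\mapsto T_\zeta H$ is analytic, and the following holds when $|\zeta|\leq L$ and $|\arg\zeta|\leq\pi/2-\gamma$.
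\begin{itemize}
\item[(a)] For every $\alpha\in\ZZ^d$, writing $[\alpha]=\min(|\alpha|/D,L)$,
\[\big|\widehat{T_\zeta H}(\alpha)\big|\leq e^{-c_0\gamma[\alpha]\re\zeta}\big(\EE|\widehat H(\alpha)|^2\big)^{1/2}.\]
\item[(b)] For every $a\in\CC$, writing $\omega(\zeta)=|\zeta|^{1/12}e^{B|\zeta|}$,
\[\int|a-F\,T_\zeta H|^2\,d\mm\leq\EE\int\big(|a-FH|+\omega(\zeta)X|H|\big)^2\,d\mm.\]
\end{itemize}
\end{lem}

Until the last step we assume that $0<p\leq1$ and $F\not\equiv0$. We define $K$ and $\gamma$ by
\[A=2(K+1),\qquad K=\frac{120B}{c_0\gamma^2}.\]
Thus $\gamma\asymp A^{-1/2}$, and $\gamma$ is as small as we wish in terms of $p$. We also set
\[\rho=e^{1/\gamma},\qquad\veps=e^{-\sqrt\rho},\qquad R=\gamma^{-1/48},\qquad M=\|F\|_{2D+2}.\]
We apply Lemma~\ref{lem:key} with some $L\geq\max(K,\rho)$ so large that $e^{-L}\|F\|_\infty\leq M$. Finally, we put
\begin{equation}\label{eq:Y}
Y=|F|+X+\sqrt\veps\,M,\qquad\mathcal Y=\EE\int Y^p\,d\mm\ll\|F\|_p^p+\veps^{p/2}M^p.
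\end{equation}

\subsection*{Step 1} We reduce the theorem to two least squares problems. For a suitable constant $c_p>0$,
\[|F|^p=c_p\int_0^\infty U_t\,\frac{dt}{t^{1+p}},\qquad\text{where}\quad U_t=\frac{t^2|F|^2}{1+t^2|F|^2}.\]
Let $(a_1,a_2)$ be $(1,0)$ for the sign $+$ and $(0,1)$ for the sign $-$. For a function $h$ on $\TT^d$ we define
\[J_t^\pm(h)=|a_1-h|^2+|a_2-tFh|^2,\qquad\phi_t^\pm=\frac{a_1+a_2t\overline F}{1+t^2|F|^2}.\]
Note that $|\phi_t^\pm|\leq1$. Completing the square gives the pointwise identities
\begin{equation}\label{eq:square}
J_t^\pm(h)=J_t^\pm(\phi_t^\pm)+\big(1+t^2|F|^2\big)|h-\phi_t^\pm|^2,\qquad J_t^+(\phi_t^+)=U_t=1-J_t^-(\phi_t^-).
\end{equation}
Write $\|h\|_{(t)}^2=\int(1+t^2|F|^2)|h|^2\,d\mm$. Let $Q_t^\pm$ be the trigonometric polynomial of degree at most $KD$ which is closest to $\phi_t^\pm$ in this norm, and put $e_\pm(t)=\|Q_t^\pm-\phi_t^\pm\|_{(t)}^2$. Both depend continuously on $t$. We will prove that
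\begin{equation}\label{eq:goal}
\int_0^\infty e_\pm(t)\,\frac{dt}{t^{1+p}}\ll\gamma^{p/48}\,\mathcal Y.
\end{equation}
Granting this, we set
\[V_+=c_p\int_0^\infty J_t^+(Q_t^+)\,\frac{dt}{t^{1+p}},\qquad V_-=c_p\int_0^\infty\big(1-J_t^-(Q_t^-)\big)\,\frac{dt}{t^{1+p}}.\]
The integrands belong to the finite-dimensional space of real trigonometric polynomials of degree at most $AD$. By \eqref{eq:square}, their $L^1$ norms are at most $\|U_t\|_1+e_\pm(t)$, so both integrals converge in that space. It also follows from \eqref{eq:square} that $V_-\leq|F|^p\leq V_+$ and that
\begin{equation}\label{eq:gap}
\int(V_+-V_-)\,d\mm=c_p\int_0^\infty\big(e_+(t)+e_-(t)\big)\,\frac{dt}{t^{1+p}}\ll\gamma^{p/48}\,\mathcal Y.
\end{equation}
From now on the sign is fixed and dropped from the notation.

\subsection*{Step 2} We construct an approximation to $\phi_t$. Consider the random function
\[H_t=\begin{cases}a_1&\text{if }tY\leq1/R,\\ \phi_t&\text{if }1/R<tY\leq R,\\0&\text{if }tY>R.\end{cases}\]
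Let $|\zeta|\leq L$ and $|\arg\zeta|\leq\pi/2-\gamma$, and write $\omega=\omega(\zeta)$. We apply part (a) of Lemma~\ref{lem:key} to $a_1-H_t$ and part (b) to $tH_t$. By Parseval's identity and \eqref{eq:square},
\[\|T_\zeta H_t-\phi_t\|_{(t)}^2\leq\EE\int\Big(|a_1-H_t|^2+\big(|a_2-tFH_t|+\omega tX|H_t|\big)^2-J_t(\phi_t)\Big)\,d\mm.\]
We estimate the integrand in the three cases.
\begin{itemize}
\item If $tY\leq1/R$, it is at most $t^2(|F|+\omega X)^2$ for the sign $+$, and it equals $U_t$ for the sign $-$. Both are at most $(1+\omega)^2t^2Y^2$.
\item If $1/R<tY\leq R$, it is at most $2\omega tY+(\omega tY)^2\leq2R^2(\omega+\omega^2)$, because $J_t(\phi_t)\leq1$.
\item If $tY>R$, it is at most $1$.
\end{itemize}
Integrating first in $t$, we obtain
\begin{equation}\label{eq:onezeta}
\int_0^\infty\|T_\zeta H_t-\phi_t\|_{(t)}^2\,\frac{dt}{t^{1+p}}\ll\Big((1+\omega)^2R^{-p}+(\omega+\omega^2)R^3\Big)\mathcal Y.
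\end{equation}
Now let $\lambda$ be the measure of Lemma~\ref{lem:sector}, and define
\[h_t=\int_\Sigma T_{\gamma w/(4B)}H_t\,d\lambda(w).\]
For $w\in\Sigma$ and $\zeta=\gamma w/(4B)$ we have $|\zeta|\leq L$ and
\[\omega+\omega^2\leq2\gamma^{1/12}\big(1+|w|^{1/2}\big)e^{\gamma|w|/2}.\]
Recall that $\lambda(\Sigma)=1$. The Cauchy--Schwarz inequality, \eqref{eq:onezeta} and Lemma~\ref{lem:sector}(a) therefore give
\begin{equation}\label{eq:approx}
\int_0^\infty\|h_t-\phi_t\|_{(t)}^2\,\frac{dt}{t^{1+p}}\ll\big(R^{-p}+\gamma^{1/12}R^3\big)\mathcal Y\ll\gamma^{p/48}\,\mathcal Y.
\end{equation}

\subsection*{Step 3} We show that the high frequencies of $h_t$ can be discarded. Suppose that $|\alpha|>KD$, so that $[\alpha]\geq K$. By Lemma~\ref{lem:key}(a), we may apply Lemma~\ref{lem:sector}(b) to a multiple of the $\alpha$th Fourier coefficient of $T_{\gamma w/(4B)}H_t$, with
\[a=\frac{c_0\gamma^2[\alpha]}{4B}=\frac{30[\alpha]}K.\]
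If $\gamma$ is small, then $\gamma\rho\geq K$ and $6\gamma\rho\geq\sqrt\rho+1$. Hence $a\gamma\rho/4\geq[\alpha]+\sqrt\rho+1$, and we get
\begin{equation}\label{eq:coeff}
|\widehat{h_t}(\alpha)|\leq\veps\,e^{-[\alpha]}\big(\EE|\widehat{H_t}(\alpha)|^2\big)^{1/2},\qquad|\alpha|>KD.
\end{equation}
Let $g_t$ be the part of the Fourier series of $h_t$ with $|\alpha|>KD$. Write $g_t=g_t'+g_t''$, according to whether $|\alpha|\leq LD$ or $|\alpha|>LD$, and put
\[\Theta_t^2=\sum_{\alpha\neq0}\EE|\widehat{H_t}(\alpha)|^2.\]
By \eqref{eq:coeff} we have $\|g_t\|_2\leq\veps\Theta_t$ and $\|Fg_t''\|_2\leq\|F\|_\infty e^{-L}\veps\Theta_t\leq\veps M\Theta_t$. Since $\ell_j\geq1$, \eqref{eq:coeff} also shows that $g_t'=P_rg$, where $r=e^{-1/D}$ and $\|g\|_2\leq\veps\Theta_t$. The inequalities of H\"older and Weissler yield
\[\|Fg_t'\|_2\leq\|F\|_{2D+2}\,\|g_t'\|_{2+2/D}\leq\veps M\Theta_t.\]
Now $\Theta_t^2$ is bounded both by $\EE\|H_t-a_1\|_2^2$ and by $\EE\|H_t\|_2^2$. Consequently
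\[\|g_t\|_{(t)}^2\leq\veps^2\big(1+4t^2M^2\big)\Theta_t^2\leq4\veps^2\,\EE\int\big(\mathbf 1_{\{tY>1/R\}}+t^2M^2\,\mathbf 1_{\{tY\leq R\}}\big)\,d\mm.\]
Since $M^2\leq Y^2/\veps$, it follows that
\[\int_0^\infty\|g_t\|_{(t)}^2\,\frac{dt}{t^{1+p}}\ll\veps^2\,\EE\int\big(R^pY^p+R^{2-p}M^2Y^{p-2}\big)\,d\mm\ll\veps R^2\,\mathcal Y\ll\gamma^{p/48}\,\mathcal Y.\]
The function $h_t-g_t$ has degree at most $KD$, so $e_\pm(t)\leq2\|h_t-\phi_t\|_{(t)}^2+2\|g_t\|_{(t)}^2$. Together with \eqref{eq:approx}, this proves \eqref{eq:goal}.

\subsection*{Step 4} Since $\gamma\asymp A^{-1/2}$, the estimate \eqref{eq:main} for $0<p\leq1$ follows from \eqref{eq:Y} and \eqref{eq:gap}. If $p>1$, we put $n=\lceil p\rceil$ and apply what we have proved to the polynomial $F^n$, with $p/n$, $nD$ and $A/n$ in place of $p$, $D$ and $A$.

Finally, the usual total degree of $F$ is at most $D$. By \eqref{eq:khinchin}, the last term of \eqref{eq:main} is at most $\exp\big(C_1D^2-e^{c\sqrt A}\big)\|F\|_p^p$, where $C_1$ depends only on $p$. This is $\ll A^{-c}\|F\|_p^p$ once $A$ exceeds a sufficiently large multiple of $\log^2(2D)$. We enlarge $C$ accordingly. \qed

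\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}
The proof has three steps. We first define $T_\zeta$. We then show that multiplication by $F$ can be moved across $T_\zeta$, at the price of replacing $F$ by a random vector-valued polynomial $F_\zeta$. Finally we show that $F_\zeta$ is close to $F$ in $L^p$.

\subsection*{Step 1} For $0<r<1$, let $\nu_r$ be defined like $\nu$, with the density $r|1-rx|^{-2}$ in place of $|1-x|^{-2}$. It is a finite measure, invariant under $x\mapsto\overline x$. Moreover $\nu_r\leq\nu$, since $|1-rx|^2=(1-r)^2+r|1-x|^2$. The formula for the Poisson kernel gives
\[\psi(\alpha):=\int|1-x^\alpha|^2\,d\nu_r(x)=\frac{2r}{1+r}\sum_{j=1}^d\ell_j\frac{1-r^{|\alpha_j|}}{1-r}.\]
We fix $r$ so close to $1$ that, for all $\alpha$,
\begin{equation}\label{eq:psi}
\psi(\alpha)\geq\frac12\sum_{j=1}^d\ell_j\min\big(|\alpha_j|,LD\big)\geq\frac{D[\alpha]}2.
\end{equation}

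Put $k=\lceil2/p\rceil$, $\theta=\gamma/(72k)$ and $S=L/\theta$. Let $\mu$ be the measure $D^{-1}\,d\nu_r(x)\,dy$ on $\TT^d\times(0,S)$, and let $\|\mu\|$ be its mass. Our probability space is that of a Poisson process with intensity $\mu$. In other words, we draw a Poisson variable $n$ with mean $\|\mu\|$, and then independent points $(x_1,y_1),\ldots,(x_n,y_n)$ with law $\mu/\|\mu\|$. For every bounded measurable $g$,
\begin{equation}\label{eq:poisson}
\EE\prod_{i=1}^ng(x_i,y_i)=\exp\left(\int(g-1)\,d\mu\right).
\end{equation}
For $\zeta\in\CC\setminus(-\infty,0]$ and $y>0$ we set
\[\sigma=\sigma(\zeta,y)=\Big(\frac\zeta{\zeta+y}\Big)^k,\qquad\xi=\theta\sigma^2,\]
and we write $\sigma_i$ and $\xi_i$ for the values at $y=y_i$. One may think of $\xi_i$ as the complex probability that the jump $x_i$ has occurred by the time $\zeta$. For $E\subset\{1,\ldots,n\}$ let
\[x_E=\prod_{i\in E}x_i,\qquad c_E=\prod_{i\in E}\xi_i\prod_{i\notin E}(1-\xi_i).\]
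For $\zeta\in\CC_0$ and a bounded random function $H$ we define
\[T_\zeta H(z)=\EE\sum_Ec_E\,H\big(z\overline{x_E}\big).\]
Here $|\sigma_i|\leq1$, so $\sum_E|c_E|\leq3^n$, which has finite expectation. Thus $T_\zeta H$ is well defined and analytic in $\zeta$. Since $\sum_Ec_E=1$, we have $T_\zeta1=1$.

\subsection*{Step 2} We identify families of numbers indexed by the sets $E$ with vectors in $(\CC^2)^{\otimes n}$. In the $i$th factor, the first coordinate corresponds to $i\notin E$ and the second to $i\in E$. Let $\ee$ be the basis vector corresponding to $E=\emptyset$. For an analytic polynomial $G$ we define
\[G_\zeta(z)=(W_1\otimes\cdots\otimes W_n)\big(G(zx_E)\big)_E,\qquad W_i=\begin{pmatrix}1-\xi_i&\xi_i\\-\sigma_i&\sigma_i\end{pmatrix}.\]
If $G$ is the constant $a$, then $G_\zeta=a\ee$.

Put $\Phi_E(z)=a-H(z)G(zx_E)$ and $\Phi=(\Phi_E)_E$. Then
\[a-G(z)\,T_\zeta H(z)=\EE\sum_Ec_E\,\Phi_E\big(z\overline{x_E}\big),\qquad(W_1\otimes\cdots\otimes W_n)\Phi=a\ee-HG_\zeta.\]
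Fix $\alpha$ and write $\chi_i=\overline{x_i}^{\,\alpha}$. The $\alpha$th Fourier coefficient of $a-G\,T_\zeta H$ is obtained by applying the row vector $\bigotimes_i(1-\xi_i,\ \xi_i\chi_i)$ to $\widehat\Phi(\alpha)$ and taking the expectation. Since $\xi_i=\theta\sigma_i^2$, a direct multiplication shows that
\[(1-\xi_i,\ \xi_i\chi_i)=v_iW_i,\qquad\text{where}\quad v_i=\big(1-\xi_i(1-\chi_i),\ -\theta\sigma_i(1-\xi_i)(1-\chi_i)\big).\]
Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\big|(a-G\,T_\zeta H)^\wedge(\alpha)\big|^2\leq\Big(\EE\prod_{i=1}^n|v_i|^2\Big)\,\EE\big|(a\ee-HG_\zeta)^\wedge(\alpha)\big|^2.
\end{equation}

To compute the first factor, we note that
\[|v_i|^2-1=-2\re\big(\xi_i(1-\chi_i)\big)+|1-\chi_i|^2\big(|\xi_i|^2+\theta^2|\sigma_i|^2|1-\xi_i|^2\big).\]
The symmetry of $\nu_r$ gives $\int(1-\overline x^{\,\alpha})\,d\nu_r=\psi(\alpha)/2$. By \eqref{eq:poisson},
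\[\EE\prod_{i=1}^n|v_i|^2=e^{-\psi(\alpha)\Xi/D},\qquad\Xi=\int_0^S\big(\re\xi-|\xi|^2-\theta^2|\sigma|^2|1-\xi|^2\big)\,dy.\]
For $\zeta\in\CC_0$ we have
\[\int_0^\infty\sigma^2\,dy=\frac\zeta{2k-1},\qquad|\sigma|^2\leq\frac{|\zeta|^2}{|\zeta|^2+y^2}.\]
Suppose now that $|\zeta|\leq L$ and $|\arg\zeta|\leq\pi/2-\gamma$, so that $|\zeta|\leq2\re\zeta/\gamma$. Then
\[\Xi\geq\frac{\theta\re\zeta}{2k}-\frac{\theta|\zeta|^2}S-\frac{5\pi}2\theta^2|\zeta|\geq\frac{\theta\re\zeta}{2k}-9\theta^2|\zeta|\geq\frac{\theta\re\zeta}{4k}.\]
In view of \eqref{eq:psi}, the first factor in \eqref{eq:CS} is at most $\exp(-2c_0\gamma[\alpha]\re\zeta)$, with $c_0=1/(1152k^2)$. Taking $a=0$ and $G=1$, we obtain part (a). Taking $G=F$ and summing over $\alpha$, we obtain
\[\int|a-F\,T_\zeta H|^2\,d\mm\leq\EE\int|a\ee-HF_\zeta|^2\,d\mm.\]
Part (b) will therefore follow once we find $X$, with the required integrability, such that
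\begin{equation}\label{eq:X}
|F_\zeta-F\ee|\leq|\zeta|^{1/12}e^{B|\zeta|}X,\qquad\zeta\in\CC_0.
\end{equation}

\subsection*{Step 3} For $u\in\CC$, let $F_{\zeta,u}$ be defined like $F_\zeta$, with $u\sigma_i$ and $u^2\xi_i$ in place of $\sigma_i$ and $\xi_i$. It is a polynomial in $u$, with $F_{\zeta,0}=F\ee$ and $F_{\zeta,1}=F_\zeta$. It is obtained from $F$ by applying, for the points $(x,y)=(x_i,y_i)$ in turn, the operator
\[\Lambda_{x,y}G(z)=\big(G(z),0\big)+\Big(u^2\xi\big(G(zx)-G(z)\big),\ u\sigma\big(G(zx)-G(z)\big)\Big).\]
This operator preserves the class of vector-valued analytic polynomials of degree at most $D$.

Let $G$ belong to this class, and suppose that $|u|\geq1$ and $|\arg\zeta|\leq3\pi/4$. The involution $(z,x)\mapsto(zx,\overline x)$ preserves $\mm\times\nu_r$. It interchanges $G(z)$ and $G(zx)$, and so it changes the sign of the second term of $\Lambda_{x,y}G(z)$. We may therefore apply Lemma~\ref{lem:twopoint} with $\eta=|u\sigma|+|u\sigma|^2$, and then Lemma~\ref{lem:energy}. This gives
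\[\int\big(\|\Lambda_{x,y}G\|_p^p-\|G\|_p^p\big)\,d\nu_r(x)\ll(\eta^p+\eta^3)\,D\,\|G\|_p^p.\]
In our sector $|\zeta+y|\geq(|\zeta|+y)/3$. Since $kp\geq2$, it follows that $\int_0^\infty(\eta^p+\eta^3)\,dy\ll|\zeta||u|^6$. Hence there is a constant $C_2$, depending only on $p$, such that
\[\frac1{\|\mu\|}\int\|\Lambda_{x,y}G\|_p^p\,d\mu(x,y)\leq\Big(1+\frac{C_2|\zeta||u|^6}{\|\mu\|}\Big)\|G\|_p^p.\]
We use this $n$ times and then average over $n$, to find that
\begin{equation}\label{eq:growth}
\EE\|F_{\zeta,u}\|_p^p\leq\exp\big(C_2|\zeta||u|^6\big)\|F\|_p^p.
\end{equation}

The function $u\mapsto|(F_{\zeta,u}-F\ee)/u|^p$ is subharmonic in $\CC$. Its value at $u=1$ is at most three times its mean on the circle $|u|=2\max(1,|\zeta|^{-1/6})$. On this circle $|\zeta||u|^6\leq64(1+|\zeta|)$, so \eqref{eq:growth} yields
\begin{equation}\label{eq:small}
\EE\|F_\zeta-F\ee\|_p^p\ll|\zeta|^{p/6}e^{64C_2|\zeta|}\|F\|_p^p,\qquad|\arg\zeta|\leq3\pi/4.
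\end{equation}
Put $C_3=64C_2+1$ and define $X$ by
\[X^p=3\int_{|\arg\zeta|<3\pi/4}|F_\zeta-F\ee|^p\,|\zeta|^{-2-p/12}e^{-C_3|\zeta|}\,d\mathbf a(\zeta).\]
By \eqref{eq:small}, we have $\EE\int X^p\,d\mm\ll\|F\|_p^p$. Finally, $|F_\zeta-F\ee|^p$ is subharmonic in $\zeta$. If $\zeta\in\CC_0$, the disc of radius $|\zeta|/2$ about $\zeta$ lies in the domain of integration, and the sub-mean value inequality on this disc gives
\[|F_\zeta-F\ee|^p\leq|\zeta|^{p/12}e^{3C_3|\zeta|/2}X^p.\]
This proves \eqref{eq:X} with $B=2C_3/p$. \qed

\section{Proofs of the Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:law}]
Put $q=\min(p,1)/2$, and choose $C$ so that Theorem~\ref{thm:mean} applies to both exponents $p$ and $q$. Suppose that the difference in the statement stays away from zero along a sequence of polynomials $f$ and intervals $I$ with $N\to\infty$. By Theorem~\ref{thm:mean}, the distributions of $f(it)$ on $I$ and of $F$ on $\TT^d$ have bounded $p$th moments. Along a subsequence they converge weakly to probability measures $\mu_1$ and $\mu_2$ on $\CC$, and $\mu_1\neq\mu_2$.

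We apply Theorem~\ref{thm:mean} to $f-w$ with the exponent $q$. Since $q<p$, we may pass to the limit, and we find that
\[\int|z-w|^q\,d\mu_1(z)=\int|z-w|^q\,d\mu_2(z),\qquad w\in\CC.\]
Away from the origin, the Fourier transform of $|z|^q$ on $\RR^2$ is a non-zero multiple of $|\cdot|^{-2-q}$. Hence every function whose Fourier transform lies in $C_c^\infty(\RR^2\setminus\{0\})$ is the convolution of $|z|^q$ with a Schwartz function, and has the same integral against $\mu_1$ and $\mu_2$. It follows that $\mu_1$ and $\mu_2$ have the same Fourier transform, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:divisor}]
Here constants may depend on $p$ and $b$. Let $k=\lceil p/2\rceil$, let $\tau_k$ be the $k$-fold divisor function, and let $\Omega(n)$ count the prime factors of $n$ with multiplicity. Since $\tau_k(mn)\leq\tau_k(m)\tau_k(n)$, the Cauchy--Schwarz inequality shows that every Dirichlet polynomial $g=\sum b_nn^{-s}$ satisfies $\|g\|_{\mathcal H^{2k}}^2\leq\sum|b_n|^2\tau_k(n)$. Moreover,
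\[\sum_{n\leq N}\tau(n)^{2b}\tau_k(n)(3/2)^{\Omega(n)}\leq N\prod_{p_j\leq N}\big(1+\mathcal O(1/p_j)\big)\ll N(\log N)^{2b_1}\]
for some constant $b_1$. Write $f=f_1+f_2$, where $f_1$ contains the terms with $\Omega(n)\leq b_2\log\log N$. As $\log(3/2)>2/5$, we get
\[\|f_1\|_{\mathcal H^{2k}}\ll\sqrt N(\log N)^{b_1},\qquad\|f_2\|_{\mathcal H^{2k}}\ll\sqrt N(\log N)^{b_1-b_2/5}.\]
By \eqref{eq:MV} applied to $f_1^k$ and $f_2^k$, and by H\"older's inequality, the same bounds hold for the $L^p$ means on $I$. For $0<\eta<1$ we have
\[\big||f|^p-|f_1|^p\big|\ll\eta|f_1|^p+\eta^{-p}|f_2|^p.\]
Take $\eta=(\log N)^{-pb_1-b-1}$ and then $b_2$ large. Replacing $f$ by $f_1$ now changes both the mean on $I$ and $\|f\|_{\mathcal H^p}^p$ by $\mathcal O\big(N^{p/2}(\log N)^{-b-1}\big)$.

It remains to apply \eqref{eq:general} to $f_1$. By \eqref{eq:khinchin}, the norm in its last term is at most $\sqrt N\exp\big(\mathcal O((\log\log N)^2)\big)$. If $A$ is at least a large multiple of $(\log\log\log N)^2$, then $e^{c\sqrt A}\geq(\log\log N)^3$, and that term is also $\mathcal O\big(N^{p/2}(\log N)^{-b-1}\big)$.
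\end{proof}

\section{Remarks and Examples}\label{sec:remarks}
Two examples show what can and cannot be expected in Theorem~\ref{thm:mean}.

\begin{ex}
The polynomial $f(s)=N^{-s}-(N-1)^{-s}$ has $\|f\|_{\mathcal H^p}\geq1$ for all $p$, while $|f(it)|\leq|t|/(N-1)$. Hence the theorem fails on $[0,T]$ when $T=o(N)$.
\end{ex}

\begin{ex}
There is no analogue for $p=\infty$. Let $f(s)=\sum_{j\leq d}\pm p_j^{-s}$, so that $\|F\|_\infty=d$, and let $|I|\geq1$. Hoeffding's inequality on a net of spacing $N^{-2}$ shows that, for some choice of signs, $|f(it)|\ll\sqrt{d\log(N|I|)}$ throughout $I$. The supremum on $I$ can therefore be comparable to $\|F\|_\infty$ for all $f$ only if $\log|I|\gg N/\log N$.
\end{ex}

\begin{rem}
The majorant $V_+$ is an integral of squared moduli of trigonometric polynomials of degree at most $AD/2$. This gives an extrapolation principle for Carleson measures. Suppose that $A\geq C\log^2(2D)$ and that a positive measure $\mu$ on $\TT^d$ satisfies $\int|Q|^2\,d\mu\leq\|Q\|_2^2$ for all trigonometric polynomials $Q$ of degree at most $AD/2$. Then
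\[\int|F|^p\,d\mu\leq(1+CA^{-c})\|F\|_p^p\]
for all analytic polynomials $F$ of degree at most $D$.
\end{rem}

The factor $(\log\log N)^2$ is needed only to absorb the last term of \eqref{eq:general}. The first term is already small on intervals of polynomial length. We therefore end with the following problem.

\begin{que}
Given $p>0$, is there a constant $C$ such that the $L^p$ mean of every Dirichlet polynomial of length $N$, over every interval of length $N^C$, is comparable to its norm in $\mathcal H^p$?
\end{que}

\end{document}
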